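\documentclass[leqno,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{convention}[equation]{Convention}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\sP}{\mathsf P}
\newcommand{\sK}{\mathsf K}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\rd}{\mathrm d}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\delbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}

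\title{An exponential bound for the number of\\ pseudo-holomorphic curves in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Doan and Walpuski showed that a super-rigid almost complex $6$--manifold contains finitely many simple curves of index zero and area at most $\Lambda$. We make this finiteness effective. For a random real-analytic almost complex structure, the expected number of such curves, over all genera and homology classes, is at most $\exp(C\Lambda^c)$ with an absolute constant $c$. Exponential growth does occur. As a consequence, the Gopakumar--Vafa invariants of primitive Calabi--Yau classes obey the same bound on every closed symplectic $6$--manifold.
\end{abstract}

\section{Introduction}

Curves of degree $d$ in a projective variety obey two classical bounds. By Castelnuovo's theorem, their genus is at most quadratic in $d$. By B\'ezout's theorem, applied to the equations of the Chow variety, the number of isolated ones is at most exponential in a power of $d$ \cite{Cat}. The first bound is now known to survive in almost complex geometry. This article is about the second:
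\begin{center}
How many isolated curves of area at most $\Lambda$\\ does a typical almost complex manifold contain?
\end{center}

Let $(M,J)$ be a closed almost complex $6$--manifold with a Riemannian metric. A $J$--holomorphic map representing $A$ has index $2\langle c_1(M,J),A\rangle$, whatever its genus. Denote by $N(J,\Lambda)$ the number of simple maps of index zero and area at most $\Lambda$, up to reparametrization. Recall that $J$ is \textbf{super-rigid} if no simple map has negative index, those of index zero are embedded and pairwise disjoint, and their normal Cauchy--Riemann operators are injective on all branched covers.

\begin{theorem}[{Doan--Walpuski \cite[Theorem 1.6]{DW}}]\label{DW}
If $J$ is super-rigid, then $N(J,\Lambda)<\infty$ for every $\Lambda$.
\end{theorem}

More precisely, for a class of divisibility $k$ they need only covers of degree at most $k$. Wendl \cite{Wen} proved that super-rigidity is generic. Paths of almost complex structures are studied in \cite{BS,DIW}. Recently, Zhang reproved Theorem~\ref{DW} by means of a genus bound that needs no genericity.

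\begin{theorem}[{Zhang \cite[Theorem 1.1]{Zha}}]\label{Zhang}
For a simple $J$--holomorphic map of area at most $\Lambda$, $\Lambda\geq1$, the genus, the number of critical points, and $\int|\II|^2$ are at most $C\Lambda^2$.
\end{theorem}

The constant is given in \cite[Sections 2 and 4]{Zha} in terms of finitely many derivatives of $J$ and the metric, so it is uniform in compact families. Both proofs of Theorem~\ref{DW} end with an argument by contradiction and give no bound for $N(J,\Lambda)$. The closest quantitative results known to us concern covering numbers of moduli spaces \cite{Swa} and genus zero Gromov--Witten invariants of projective varieties \cite{McL}.

Periodic orbits suggest what to expect. Their number grows at most exponentially for a dense set of diffeomorphisms \cite{AM}, arbitrarily fast for a locally comeager set \cite{Kal}, and at most like the exponential of a power for almost every diffeomorphism \cite{KH}. We therefore measure genericity by probability.

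\begin{definition}\label{random}
Let $M$ and $J_0$ be real-analytic. Embed $M$ analytically in the ball of radius $\frac12$ in $\R^{13}$. Set $\fg=\mathfrak{gl}(TM)$; if $J_0$ is compatible with an analytic symplectic form $\omega$, one may instead set $\fg=\mathfrak{sp}(TM,\omega)$. Choose finitely many analytic sections $e_i$ spanning every fibre of $\fg$. Let $(Y_\iota)_{\iota\in I}$ be the products of the $e_i$ with the monomials on $\R^{13}$. Give $\Theta=[-1,1]^I$ the uniform product probability measure and set
\[
Y_\theta=\sum_\iota\theta_\iota Y_\iota,\qquad J_\theta=e^{Y_\theta}J_0e^{-Y_\theta}.
\]
The $e_i$ are scaled so that $|Y_\theta|\leq1$. We call $J_\theta$ a \textbf{random almost complex structure}.
\end{definition}

Our main result is the following effective form of Theorem~\ref{DW}.

\begin{theorem}\label{main}
There is an absolute constant $c$ and, for every random almost complex structure, a constant $C$ such that for all $\Lambda,T\geq2$
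\[
N(J_\theta,\Lambda)\leq T^{C\Lambda^c}
\]
outside a set of probability at most $e^{-T}$. Moreover, $J_\theta$ is almost surely super-rigid.
\end{theorem}

Summing over $T$, or taking $T=\Lambda$ and using the Borel--Cantelli lemma, gives the next statement, with a larger $c$.

\begin{cor}\label{expect}
The expectation of $N(J_\theta,\Lambda)$ is at most $\exp(C\Lambda^c)$, and almost surely
\[
N(J_\theta,\Lambda)\leq\exp(\Lambda^c)\quad\text{for all large }\Lambda.
\]
Super-rigid structures with this growth are $C^\infty$--dense among the almost complex structures on a closed $6$--manifold, and among those compatible with a given symplectic form.
\end{cor}

For the last sentence, note that every symplectic form is analytic for some analytic structure \cite{KL}, that analytic $J_0$ are dense, and that the $e_i$ may be arbitrarily small.

If $A$ is primitive and $\langle c_1,A\rangle=0$, then the Gopakumar--Vafa invariant $n^g_A$ is a signed count of embedded curves for a super-rigid $J$ \cite{Zin,DWc}.

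\begin{cor}
For every closed symplectic $6$--manifold there is a constant $C$ such that $\sum_{A,g}|n^g_A|\leq\exp(C\Lambda^c)$ for $\Lambda\geq2$. The sum is over all $g$ and all primitive $A$ with $\langle c_1,A\rangle=0$ and $\langle[\omega],A\rangle\leq\Lambda$.
\end{cor}

\begin{example}
The exponent $c$ cannot be less than one; cf.~\cite{IP}. Let $M$ be the product of a circle with the mapping torus of a hyperbolic matrix in $\mathrm{Sp}(4,\Z)$ acting on $T^4$. It is symplectic with $c_1=0$. An orbit of minimal period $n$ gives a torus of area $n$, and there are exponentially many such orbits. For a split circle-invariant $J$, each of these tori is regular and is the only holomorphic torus in its free homotopy class. Its fundamental group injects as a maximal abelian subgroup, and $M$ is aspherical. Hence tori in this class neither degenerate nor become multiple covers, and the class is represented for every compatible $J$.
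\end{example}

\begin{remark}
We do not determine the optimal $c$, and the value produced by the proof is large. Nor do we prove the bound for almost every perturbation of a merely smooth $J_0$. In the smooth category we obtain only the density statement.
\end{remark}

A curve of area at most $\Lambda$ has polynomially many characteristic length scales. Discarding everything below a wide gap in these scales leaves an approximately holomorphic curve with controlled geometry (Section~\ref{approx}). Such approximate curves lie in few analytic Kuranishi charts, of dimension polynomial in $\Lambda$ (Section~\ref{charts}). With high probability each of them is very close to an embedded curve (Section~\ref{trans}) that is super-rigid with a definite spectral gap (Section~\ref{super}). The original curve must then be this embedded curve, and B\'ezout's theorem counts the possibilities. The gap may occur at a doubly exponentially small scale. The final bound is a single exponential because the number of charts and the degree in B\'ezout's theorem depend only on the logarithm of that scale. The measure estimates follow the method of Yomdin \cite{Yom} and Kaloshin--Hunt \cite{KH}.

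\begin{convention}\label{conv}
Fix a random almost complex structure and $\Lambda\geq2$. We write $J=J_\theta$ and use the $J$--invariant part $g$ of the Euclidean metric. Constants $C$, and those implicit in $\lesssim$, depend only on Definition~\ref{random}. The letter $\sP$ stands for a number $C\Lambda^c$ with absolute $c$, and $\sK$ for a number $e^{\sP}$. Both may increase from one occurrence to the next. They never depend on the two further parameters $T\geq\sP$ and $S\geq\sK$. A positive quantity is
\begin{itemize}
\item \textbf{mild} if it is at most $T^{\sP}$,
\item \textbf{moderate} if it is at most $e^{\sK T}$,
\item \textbf{appreciable} if it is at least $e^{-\sK T}$, and
\item \textbf{negligible} if it is at most $e^{-ST/\sK}$.
\end{itemize}
The parameter $S$ is fixed last, as a number $\sK$ much larger than all those that occur before. Probabilities are understood as outer measures.
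\end{convention}

\section{Propagation of smallness}

All global unique continuation estimates below come from two lemmas. The computation in the first also underlies \cite[Section 2]{Zha}.

\begin{lemma}\label{energy}
Let $\sigma$ be a $W^{1,4}_{\rm loc}$ section of a Hermitian bundle with a unitary connection over a Riemann surface. Suppose that $L\geq1$ and that $B$ is a function with
\[
|\sigma|\leq1,\qquad|\delbar\sigma|\leq B(|\sigma|+e^{-L}),\qquad|F_\nabla|\leq B^2.
\]
Set $w=\frac12\log(|\sigma|^2+e^{-2L})$. For every compactly supported Lipschitz function $0\leq\chi\leq1$,
\[
\int\chi^2|\rd w|^2\lesssim L\int\chi^2B^2+L\int\chi|\rd\chi|(|\rd w|+B).
\]
\end{lemma}

\begin{proof}
Set $\rho=e^w$ and $\alpha=\rho^{-2}\langle\nabla\sigma,i\sigma\rangle$, with the real inner product. Then $\alpha=*\rd w+O(B)$. In a conformal coordinate $s+it$,
\[
\rd\alpha(\partial_s,\partial_t)=\rho^{-2}\langle F_\nabla(\partial_s,\partial_t)\sigma,i\sigma\rangle+2H(i\nabla_s\sigma,\nabla_t\sigma),
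\]
where $H$ is the symmetric form with $H(a,a)=\rho^{-2}|a|^2-\rho^{-4}(\langle a,\sigma\rangle^2+\langle a,i\sigma\rangle^2)$. Since $0\leq H\leq\rho^{-2}$ and $|i\nabla_s\sigma-\nabla_t\sigma|\lesssim B\rho$, polarization gives $\rd\alpha\gtrsim-B^2$. Multiply by $\chi^2(w+L)$, note that $0\leq w+L\leq L+1$, and integrate by parts.
\end{proof}

\begin{lemma}\label{capacity}
Let $A,\ell\geq1$. Let $\Omega$ be a subset of a Riemannian surface, any two points of which are joined in $\Omega$ by a path of length at most $\ell$. Suppose that the balls of a fixed radius about its points are uniformly bi-Lipschitz to discs. Let $0\leq f\leq1$ be a function on their union with $C^{1/2}$--norm at most $e^\ell$. Suppose that $L\geq CA\ell$ and that $w=\frac12\log(f^2+e^{-2L})$ satisfies $\int|\rd w|^2\leq AL$.

If $f\leq e^{-L}$ at $CA$ points of $\Omega$ with mutual distances at least $e^{-\ell}$, then $f\leq e^{-L/(CA)}$ on $\Omega$.
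\end{lemma}

\begin{proof}
By the Poincar\'e inequality, the means of $w$ over concentric discs $D_a\subset D_b$ satisfy
\begin{equation}\label{means}
|w_{D_a}-w_{D_b}|^2\lesssim(1+\log(b/a))\int_{D_b}|\rd w|^2.
\end{equation}
Along a shortest chain of discs of fixed radius, the means change by $O(\sqrt{\ell AL})$. Hence there is a number $\bar w$ within $L/20$ of the mean over every disc of radius about $e^{-\ell}$ centred in $\Omega$.

Near each of the given points, $w\leq-L+1$ on a disc of radius $e^{-2L-2\ell}$. If $\bar w\geq-L/2$, then by \eqref{means} each point accounts for energy $\gtrsim L$, in disjoint discs. This is too much, so $\bar w<-L/2$. If $f(z)=e^{-\gamma}$ with $\gamma\leq L/4$, then $w\geq-\gamma-1$ on the disc of radius $e^{-2\gamma-2\ell-2}$ about $z$. Now \eqref{means} gives $L^2\lesssim(\gamma+\ell)AL$, so $\gamma\gtrsim L/A$.
\end{proof}

We also use analyticity. A \textbf{sheet} of radius $s$ is an embedded $J$--holomorphic geodesic disc of radius $s$ on which $s|\II|$ is below a small constant. After shrinking by a fixed factor, a sheet is the graph of a function that extends holomorphically, with uniform bounds, to a complex neighbourhood of size $\gtrsim s$ \cite{Mor}. The squared Euclidean distance to the sheet extends in the same way, as do bounded solutions on it of the linearized equation and of its adjoint.

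By the \textbf{two-constants theorem} we mean the following standard fact. Let $f$ be holomorphic with $|f|\leq1$ on a ball in $\C^2$, and let $|f|\geq e^{-L}$ somewhere in the half ball. Then the mean of $\log|f|$ over any real disc of relative radius $\lambda$ in the half ball is $\gtrsim-(L+1)\log(2/\lambda)$. Being a bound for a mean, this passes to products.

\section{Approximate curves}\label{approx}

In this section $u\colon\Sigma\to M$ consists of one simple $J$--holomorphic curve, or of two with distinct images, and has area $\lesssim\Lambda$. Fix a small $r_0>0$ and write $d_p=\dist(\cdot,p)$. The mean curvature of $u$ is bounded, so the monotonicity formula gives
\begin{equation}\label{mono}
\operatorname{area}(u^{-1}B_s(p))\lesssim\Lambda s^2,\qquad\int_{u^{-1}B_{r_0}(p)}d_p^{-2}|\nabla^\perp d_p|^2\lesssim\Lambda.
\end{equation}

\begin{lemma}\label{special}
There is a non-empty set $Z\subset M$ of at most $\sP$ points with the following property. Set $r=\min\{r_0,\dist(u,Z)\}$. On $\{r>0\}$, the map $u$ is an immersion and $|\II|\lesssim1/r$.
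\end{lemma}

\begin{proof}
Push forward $|\II|^2\,\mathrm{vol}$ to $M$ and add a unit mass at each critical value. The total mass is at most $\sP$ by Theorem~\ref{Zhang}. If $B_s(y)$ has mass less than a small $\eps_0$ and $s\leq r_0$, then $|\II|\lesssim1/s$ over $y$; this is the $\eps$--regularity theorem of Choi and Schoen \cite{CS}, whose blow-up proof applies unchanged. About each point take the smallest closed ball of mass at least $\eps_0$, if it has radius at most $r_0$. Select disjoint balls among these greedily, smallest first, and let $Z$ consist of their centres and one arbitrary point.
\end{proof}

Give $\{r>0\}$ the metric $\tilde g=r^{-2}u^*g$. For a small fixed $c_0$, the disc $D(z)$ of radius $c_0r(z)$ about $z$ is a sheet, and remains one when enlarged a hundred times. By \eqref{mono}, the set $\{r\geq e^{-T}\}$ has $\tilde g$--area at most $\sP T$. Therefore, two points in one of its components are joined by a path of $\tilde g$--length at most $\sP T$ in $\{r\geq e^{-T}/2\}$.

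\begin{lemma}\label{thin}
Fix $\delta>0$. There are $\eta\geq1/\sP$ and a set $\mathcal R$ of at most $\sP$ radii, containing $0$, $r_0$, and the distances between points of $Z$, with the following property. If $a<b\leq r_0$ are consecutive in $\mathcal R$ and $p\in Z$, then the part of $\Sigma$ over the shell $\{a/\eta<d_p<\eta b\}$ is a union of annuli crossing the shell. For each annulus there is one complex line $\lambda\subset T_pM$ such that all its sheets, rescaled by $1/r$, are $\delta$--close to $\exp_p\lambda$ in $C^1$.
\end{lemma}

\begin{proof}
For each $p\in Z$, add to $\mathcal R$ the radii $s$ at which the integral of $|\II|^2+d_p^{-2}|\nabla^\perp d_p|^2$ over $u^{-1}B_s(p)$ first reaches a multiple of $\eta$. On a shell $r=d_p(1+O(\eta))$, and interpolation on sheets gives $r|\II|+|\nabla^\perp d_p|\lesssim\eta^{1/4}$. Thus $d_p$ has no critical points, the components are annuli, and each sheet is close to a complex line through $p$.

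It remains to see that this line does not drift. The Chern connection has no torsion of type $(1,1)$, so $\rd u$ is holomorphic with respect to it. Hence the lift of $u$ to $\mathbf P(TM)$ by its tangent lines is pseudo-holomorphic. By \eqref{mono}, the level circles of $d_p$ lift to loops of length at most $\tau=C\Lambda\eta^{1/4}$. If the lifted annulus had diameter much greater than $\tau$, it would contain a subannulus of diameter $C'\tau$ with $C'$ large. That subannulus has area $\lesssim\tau^2$ by Stokes' theorem for a local taming form, and area $\gtrsim(C'\tau)^2$ by monotonicity. This is a contradiction, so it suffices to take for $\eta$ a small multiple of $\Lambda^{-4}$.
\end{proof}

The complement of the shells has $\tilde g$--area at most $\sP$. Fix a small $\delta_0\ll c_0$. A \textbf{pair} over $z$ is a point $z'$ whose sheet is the graph of a normal field $\sigma$ over $D(z)$, with $u(z')=\exp\sigma(z)$ and
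\[
\Delta(z,z')=r(z)^{-1}\sup_{D(z)}|\sigma|<\delta_0.
\]
The pairs form a surface $\Gamma$, which maps to $\{r>0\}$ by a local homeomorphism with $\lesssim\Lambda$ points in each fibre. The function $\Delta$ is uniformly Lipschitz for $\tilde g$, and $\{\Delta\leq\delta_0/2\}$ is proper over $\{r>0\}$. We apply Lemma~\ref{thin} with $\delta\ll\delta_0$.

\begin{lemma}\label{pairs}
Let $\gamma$ be a path of length at most $\sP T'$ in $\{r\geq e^{-T'}/2\}$, with $T'\geq1$. If $L\geq\sP T'$ and a pair over its initial point has $\Delta\leq e^{-L}$, then $\gamma$ lifts to $\Gamma$ and $\Delta\leq e^{-L/\sP}$ along the lift.
\end{lemma}

\begin{proof}
The tangent vectors of the graph of $\sigma$ are $X+\nabla^\perp_X\sigma$, up to an error $O((1+|\II|)|\sigma||X|)$. Since they form a complex line, $\sigma$ satisfies the hypotheses of Lemma~\ref{energy} on $\Gamma$ with $B=C(1+|\II|)$. By Theorem~\ref{Zhang}, $\int_\Gamma B^2\leq\sP$.

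For pairs between two given annuli of a shell, $\Delta$ is within $\delta_0/100$ of a number that depends only on the two lines. Replace $\Delta$ by this number, interpolating near the ends of the shell, and compose with a cutoff function. This gives a function $\chi_1$ that equals $1$ on $\{\Delta\leq\delta_0/10\}$ and $0$ on $\{\Delta\geq\delta_0/2\}$. Its derivative is bounded and supported in a set of area at most $\sP$. On that set $\sup_{D(z)}|\sigma|\gtrsim r$, while $|\sigma|\leq r$ on a larger disc. The similarity principle \cite[Section 2.3]{MS} therefore bounds $\int_{D(z)}|\rd\log|\sigma||$, and so $\int|\rd\chi_1|(|\rd w|+B)\leq\sP$.

Let $\chi_2$ pass linearly in $\log r$ from $1$ at $r=e^{-L}$ to $0$ at $r=e^{-2L}$. Then $\int|\rd\chi_2|^2\leq\sP/L$. Lemma~\ref{energy} with $\chi=\chi_1\chi_2$ gives $\int\chi^2|\rd w|^2\leq\sP L$.

Lift $\gamma$ for as long as $\Delta\leq\delta_0/20$. Lemma~\ref{capacity} gives $|\sigma|\leq e^{-L/\sP}$ on a neighbourhood of fixed radius of the lift, and the two-constants theorem gives $\Delta\leq e^{-L/\sP}$. So the lift never stops.
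\end{proof}

Fix a small constant $c_1$, to be specified in Section~\ref{charts}, and take $\delta\ll c_1$. Using a finite atlas, fix a grid of $\sP$ analytic submanifolds of codimension two, called \textbf{transversals}, and a cover of $M$ by $\sP$ balls of radius $1/\sP$. Both are taken as fine as the proof of Proposition~\ref{coarse} requires.

\begin{definition}\label{defapprox}
An \textbf{approximate curve} at scale $T$ is a smooth map $v$ to $M$ from a closed, possibly disconnected, Riemann surface with marked points, such that:
\begin{enumerate}
\item The energy, the genus, and the number of marked points are at most $\sP$. Each component has at least three marked points. The hyperbolic metric on their complement has systole at least $1/(\sP T)$.
\item $|\delbar_Jv|\leq c_1|\rd v|$, and $\|\delbar_Jv\|_{L^2}$ is negligible.
\item Every connected set whose image has diameter at least $c_1$ is joined to a marked point by a path whose image has length at most $c_1$. The images of the marked points lie on transversals and are at least $1/\sP$ apart.
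\item Each component has a \textbf{window}. This is a ball $U$ of the cover such that the component meets $\frac12U$ and, over $U$, the map $v$ consists of at most $\sP$ embedded discs. These discs are negligibly $C^1$--close to sheets much larger than $U$. For any two of these sheets $D$ and $D'$, the distance to $D'$ is at least $e^{-\sP T}$ somewhere on $D\cap2U$.
\end{enumerate}
\end{definition}

\begin{prop}\label{coarse}
Let $T_0\geq\sP$. For some integer $0\leq i\leq\sP$ there are an approximate curve $v$ at scale $T=S^{4i}T_0$ and a set $Z_0\subset M$ with the following properties.
\begin{enumerate}
\item The image of $u$ lies within negligible distance of that of $v$. Each component of $u$ is homologous to a non-negative combination of components of $v$, and every component of $v$ occurs in one of these combinations.
\item The set $Z_0$ has at most $\sP$ points, at least $e^{-T}$ apart. At distance $s\geq e^{-ST}$ from $Z_0$, the map $u$ is immersed and $|\II|\lesssim1/s$.
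\end{enumerate}
\end{prop}

\begin{proof}
\emph{The gap.} Choose at most $\sP$ base points forming a $c_0$--net of $\{r\geq r_0/(4|Z|)\}$. List the numbers $\log(1/a)$ for $a\in\mathcal R$ and the numbers $\log(1/\Delta)$ for all pairs over base points. The list has at most $\sP$ entries. Choose $i$ so that none lies in $(T,S^4T]$.

The set $Z$ then splits into clusters of diameter less than $e^{-S^4T}$, at least $e^{-T}$ apart. Let $Z_0$ contain one point of each; this gives (2). Set $\eps=e^{-ST}$. Lemma~\ref{thin} applies to the shells $\{\eps^2\leq d_p\leq e^{-2T}\}$, $p\in Z_0$.

Let $\Sigma_s$ be the part of $\Sigma$ at distance at least $s$ from $Z_0$. Every component of $\Sigma_\eps$ contains a base point. Otherwise it would lie in a ball of radius $r_0$. The first variation formula would then bound its area by its boundary length, which is at most $\sP\eps$, although it crosses a shell. Since $\Sigma_\eps$ is obtained from $\Sigma_{e^{-2T}}$ by attaching collars, every component of the latter also contains a base point.

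\emph{Close pairs.} Call a pair over $\Sigma_\eps$ \textbf{close} if $\Delta\leq e^{-S^2T}$. Continue a close pair to a base point by Lemma~\ref{pairs}. There $\Delta<e^{-T}$, so $\Delta<e^{-S^4T}$ by the choice of $i$. Continuing back shows that the original pair has $\Delta\leq e^{-S^3T}$. Hence closeness is an open and closed condition, and an equivalence relation on sheets. The same argument shows that a pair over $\Sigma_{e^{-2T}}$ that is not close has $\Delta\geq e^{-\sP T}$.

\emph{Averaging.} Replace each class of sheets $D_1,\dots,D_k$ by its centre of mass; cf.~\cite{Wei}. Let $\pi_j$ be the nearest-point projection to $D_j$ in $\R^{13}$. Let $\Pi(y)$ be the orthogonal projection closest to the mean of the normal projections at the points $\pi_j(y)$. By the implicit function theorem, the equation $\Pi(y)\sum_j(y-\pi_j(y))=0$ defines a surface $\eps^2$--close in $C^1$ to each $D_j$. Retract it to $M$.

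This construction is local and symmetric in the $D_j$. The centres therefore patch to an immersed surface, which we truncate at distance $2\eps$ from $Z_0$. Nearest-point projection makes the corresponding part of $\Sigma$ a covering space of it. In particular, its genus is at most $\sP$.

Each end is a multi-valued graph of slope $\lesssim\delta$ over a complex line. Cut off the graphing function between the radii $3\eps$ and $4\eps$, and cap the end by a branched cover of a disc in that line. Let $v$ be the resulting map, with the induced conformal structure. The caps have area at most $\sP\eps^2$. This gives Definition~\ref{defapprox}(2) and assertion (1).

\emph{Windows and marked points.} Choose the windows near base points. The separation of their sheets follows from the lower bound for $\Delta$ and the two-constants theorem. A connected set whose image has diameter at least $c_1$ contains a point with $r\geq1/\sP$. So we may take the marked points to be a fine net in that region, chosen one at a time on transversals and with separated images.

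Finally, the conformal metric $v^*g/\max\{r,e^{-3T}\}^2$ has area at most $\sP T$. A loop shorter than $1/\sP$ in this metric lies in a disc containing at most one marked point. Hence essential annuli have modulus at most $\sP T$, and the collar lemma bounds the systole.
\end{proof}

\section{Kuranishi charts}\label{charts}

We now place all approximate curves at scale $T$ in a mild number of charts of dimension at most $\sP$.

\begin{lemma}\label{base}
Given a mild number $m$, there is a mild number of marked \textbf{base surfaces} $(\Sigma,j)$ as in Definition~\ref{defapprox}(1) with the following property. The domain of every approximate curve is isomorphic to some $(\Sigma,j_\mu)$, where $\mu$ is a harmonic Beltrami differential with $|\mu|\leq1/m$.
\end{lemma}

\begin{proof}
By the Ahlfors--Weill theorem \cite{AW} and Nehari's bound, a Beltrami differential of norm $s<\frac13$ is Teichm\"uller equivalent to a harmonic one of norm at most $3s$. Hence a small ball in Teichm\"uller space is covered by $C^{\sP}$ balls of half the radius. By Rafi and Tao \cite{RT}, the surfaces of a given type with systole at least $1/(\sP T)$ form a set of Teichm\"uller diameter $\lesssim\log(\sP T)$ in moduli space. The Teichm\"uller metric is geodesic, so the claim follows by iterating the covering.
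\end{proof}

Fix a base surface. Give it a conformal metric of bounded geometry that is cylindrical on the collars of short geodesics, flat on discs filling in the cusps, and comparable to the hyperbolic metric elsewhere. Its area is at most $\sP T$ and its total absolute curvature is at most $\sP$. Harmonic Beltrami differentials of norm one have mild $W^{1,4}$--norm. Remove a piece of length $\sP$ from both ends of each collar and call what remains a \textbf{neck}. The complement of the necks, the \textbf{body}, has at most $\sP$ components, each of diameter at most $\sP$.

Let $v$ be an approximate curve on $(\Sigma,j_\mu)$, with $\mu$ small. By the length--area inequality, each neck and each disc of radius $1/\sK$ is surrounded by circles whose images have length at most $c_1$. The enclosed region contains at most one marked point. By Definition~\ref{defapprox}(3), its image has diameter $\lesssim c_1$. This use of marked points goes back to Gromov \cite{Gro}.

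If $c_1$ is small, Definition~\ref{defapprox}(2) and the Calder\'on--Zygmund inequality show that $\|\rd v\|_{L^8}$ is mild. By interpolation, $\|\delbar_Jv\|_{L^4}$ is negligible. On a flat cylinder, let $\tau$ be the distance to the boundary. If $|\delbar\xi|\leq Cc_1|\rd\xi|+f$, then
\begin{equation}\label{cyl}
\sup|\xi|+\|(1+\tau)\rd\xi\|_{L^4(\tau\geq1)}\lesssim\|(1+\tau)f\|_{L^4}+\sup_{\tau\leq1}|\xi|,
\end{equation}
uniformly in the length. Indeed, the kernel of $\partial\delbar^{-1}$ on the cylinder decays exponentially, and $(1+\tau)^{-1}$ is bounded in $L^{4/3}$. In particular, $\|(1+\tau)\rd v\|_{L^4}\lesssim c_1$ on each neck.

Choose $\sP$ \textbf{sample points} $z_i$ in each component of the body. They include the marked points and are at least $1/\sP$ apart.

\begin{lemma}\label{sample}
Let $v$ and $v'$ be approximate curves for $J_\theta$ and $J_{\theta'}$ on $(\Sigma,j_\mu)$ and $(\Sigma,j_{\mu'})$.
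\begin{enumerate}
\item Let $L\geq\sP\log T$, with $e^L$ mild. If $\mu$, $\mu'$, $J_\theta-J_{\theta'}$, and all $v(z_i)-v'(z_i)$ are at most $e^{-2L}$, then $\|v-v'\|_{W^{1,4}}\leq e^{-L/\sP}$.
\item The linearization $\fd$ of $\delbar_{J,j}$ at $v$ satisfies $\|\xi\|_{W^{1,4}}\leq T^{\sP}(\|\fd\xi\|_{L^4}+\max|\xi(z_i)|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), set $\sigma=\exp_v^{-1}v'$ where $\dist(v,v')<r_0$, and let $\chi$ be a cutoff function of this distance. Then
\[
|\delbar\sigma|\lesssim(|\rd v|+|\rd v'|)|\sigma|+f,\qquad\|f\|_{L^2}\leq e^{-L}.
\]
On the support of $\rd\chi$, and where $\chi\neq1$, both $|\rd\chi|$ and $|\rd w|$ are $\lesssim|\rd v|+|\rd v'|$. By Lemma~\ref{energy}, the function $\min\{1,\dist(v,v')\}$ satisfies the hypotheses of Lemma~\ref{capacity} on each component of the body, with $A=\sP$ and $\ell=\sP\log T$. So it is at most $e^{-L/\sP}$ there.

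On a neck, in local coordinates on $M$, the difference $\xi=v'-v$ satisfies $|\delbar\xi|\lesssim c_1|\rd\xi|+|\rd v||\xi|+f$. For small $c_1$ the middle term is absorbed in \eqref{cyl}, which extends the bound to the necks. Elliptic estimates give the bound in $W^{1,4}$.

For (2), normalize $\sup|\xi|=1$. If $\|\fd\xi\|_{L^4}$ and all $|\xi(z_i)|$ were at most $e^{-2L}$ with $L=\sP\log T$, then the same argument would give $\sup|\xi|<1$.
\end{proof}

A \textbf{cell} is a product of intervals in $\Theta$.

\begin{prop}\label{chart}
There is a partition of $\Theta$ into cells with sides at least $T^{-\sP}$, and a mild number of \textbf{charts} over each cell. A chart consists of a base surface $\Sigma$, a cube $X$ of side at least $T^{-\sP}$, a vector space $E$, and families
\[
u_{\theta,x}\in C^{1,1/2}(\Sigma,M),\qquad\kappa(\theta,x)\in E\qquad(x\in X).
\]
They have the following properties.
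\begin{enumerate}
\item The dimensions of $X$ and $E$ are at most $\sP$, and $\dim X-\dim E$ is the index of $u_{\theta,x}$. If $\kappa(\theta,x)=0$, then $u_{\theta,x}$ is $J_\theta$--holomorphic.
\item The map $\kappa(\theta,\cdot)$ is holomorphic, with a mild bound, on the polydisc spanned by $X$. Both families are defined for all $Y$ in a $C^{10}$--ball of radius $T^{-\sP}$ about $Y_\theta$, and have mild derivatives in $(Y,x)$ up to order four.
\item For every approximate curve $v$ for $J_\theta$ there are a chart and $x\in\frac14X$ such that $\kappa(\theta,x)$ and $\sup|u_{\theta,x}-v|$ are negligible. Such a point $(\theta,x)$ is called \textbf{relevant}.
\item Each component of $\Sigma$ has a \textbf{small window}, a ball $U'$ of radius $1/\sP$. At relevant points the component meets $\frac12U'$. Over $U'$ there are no sample points, the elements of $E$ vanish, and $u_{\theta,x}$ consists of at most $\sP$ sheets, separated as in Definition~\ref{defapprox}(4).
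\end{enumerate}
\end{prop}

\begin{proof}
Let $L=\sP\log T$, with $\sP$ to be chosen. Subdivide finitely many coordinates so that $Y_\theta$ varies by much less than $e^{-2L}$ in $C^{10}$ on each cell. Apply Lemma~\ref{base} with $m=e^{2L}$. Sort the approximate curves over a cell by their base surface, their windows, the transversals through their marked points, and their values at the sample points up to $e^{-2L}$. The number of classes is mild. By Lemma~\ref{sample}(1), each class has diameter at most $e^{-L/\sP}$ in $W^{1,4}$. Choose a member $v_0$ of each class.

Consider $\fd$ at $v_0$ on the sections vanishing at the sample points. The annihilator of its image in $L^{4/3}$ has dimension at most $\sP$. Choose an Auerbach basis $\eta_\nu$ of it, and dual elements $f_\nu\in L^4$ of norm one. In each window, choose $\sP$ disjoint balls centred on the corresponding component and away from the images of the sample points. Over one of these balls all $f_\nu$ have norm at most $1/\sP$. Cut them off there, and let $U'$ be a concentric ball smaller by a fixed factor.

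Each $\fd^*\eta_\nu$ is a measure of mild mass, so we may also mollify the $f_\nu$ at a scale $T^{-\sP}$. The matrix $\langle\eta_\nu,f_{\nu'}\rangle$ stays close to the identity. Let $E$ be the span of the modified $f_\nu$. By Lemma~\ref{sample}(2),
\begin{equation}\label{iso}
(\xi,\dot\kappa)\mapsto\bigl(\fd\xi-\dot\kappa,\ (\xi(z_i))_i\bigr)
\end{equation}
is an isomorphism on $W^{1,4}\oplus E$ with mild inverse.

Write $u$ as the retraction of $v_0+\xi$ to $M$. Identify its $(0,1)$--forms with those of $v_0$ by a fixed pointwise projection. Let $x=(\mu,(w_i))$, where $\mu$ is harmonic and $w_i\in M$ is near $v_0(z_i)$. If $z_i$ is marked, then $w_i$ is confined to its transversal. Solve
\begin{equation}\label{thick}
\delbar_{J,j_\mu}u=\kappa\in E,\qquad u(z_i)=w_i.
\end{equation}
This equation is analytic in $(\xi,\kappa,x)$ with mild bounds. The implicit function theorem gives a unique solution in a ball of radius $T^{-\sP}$ that does not depend on $L$. Choose $L$ so large that the whole class lies well inside this ball. Together with Schauder estimates, this proves (2) and (3). Property (4) follows from (3), elliptic regularity, and the two-constants theorem.

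For a component of genus $\mathrm g$ with $k$ marked points and $n$ sample points,
\[
\dim X=(6\mathrm g-6+2k)+6n-2k,\qquad\dim E=6n-2\langle c_1,[u]\rangle-6(1-\mathrm g).
\]
This proves (1).
\end{proof}

\section{Quantitative transversality}\label{trans}

Let $F(\theta,x)$ take values in $\R^R$. Its derivative is \textbf{$\lambda$--onto} at a point if, for every unit covector $a$, some partial derivative of $a\cdot F$ with respect to a coordinate of $\theta$ or $x$ is at least $\lambda$ in absolute value.

\begin{lemma}\label{avoid}
Let $Q$ be a cell and $X$ a cube, both with appreciable sides, and let $R,\dim X\leq\sK$. Suppose that $F$ has moderate derivatives up to order two in $(Y,x)\in C^{10}\times X$. For $\lambda\leq1$, the probability in $Q\times X$ that $|F|\leq s$ and $\rd F$ is $\lambda$--onto is at most $(e^T/\lambda)^{\sK}s^R$.
\end{lemma}

\begin{proof}
The norm $\|Y_\iota\|_{C^{10}}$ decays exponentially in the degree of the monomial. So only monomials of degree $\lesssim\sK T+\log(1/\lambda)$ matter. Choosing coordinates one at a time gives an $R\times R$ minor of $\rd F$ of size at least $\lambda^R$. Fix the choice of minor and all other coordinates. Cover the remaining box by cubes of side $(\lambda/e^T)^{\sK}$. On each cube containing a point where the minor is at least $\lambda^R$, the map $F$ is injective with Jacobian at least $\lambda^R/2$. Apply the change of variables formula and sum.
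\end{proof}

Analytic perturbations cannot be localized, but they can imitate point masses at a moderate price.

\begin{lemma}\label{point}
Let $D$ be a sheet through $y_0$, written as a graph over its tangent plane with coordinate $\zeta$, $\zeta(y_0)=0$. Let $W$ be a section of $\fg$. Suppose that both extend holomorphically to the radius $s\geq1/\sK$, with $W$ moderately bounded. For every $L\geq\sK T$ there are a function $k$ supported in $B_s(y_0)$ and a finite sum $Y=\sum c_\iota Y_\iota$ such that
\[
\|k\|_{C^{10}}\leq\sK L^C,\qquad\sum|c_\iota|\leq e^{\sK L},\qquad\|Y-kW\|_{C^{10}}\leq e^{-L},
\]
and $|\int_Dkf\,\rd\zeta-f(y_0)|\leq e^{-L}$ for every $f$ that is holomorphic and bounded by one on $\{|\zeta|<s\}\subset\C^2$.
\end{lemma}

\begin{proof}
Let $A$ be a large constant, $\omega=A^2L/s$, and $d=\lceil A^3L/s^2\rceil$. Let $\chi$ be a cutoff function supported in $B_{s/2}(y_0)$ and equal to one on $B_{s/4}(y_0)$. Set
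\[
G=(1-|y-y_0|^2)^d,\qquad K=\frac{\sin\omega\zeta_1\,\sin\omega\zeta_2}{\pi^2\zeta_1\zeta_2},\qquad k=\chi GK.
\]
The number $\int_Dkf$ is the Fourier inversion integral of $\chi Gf$ at the origin, truncated at frequency $\omega$. Beyond that frequency, shift the contour by a small multiple of $s/A$ in the region where $\chi=1$. Since $G\leq e^{-A^3L/C}$ outside $B_{s/8}(y_0)$, this bounds the Fourier transform by $e^{-AL/C}$. Interpolating with its polynomial decay gives the last assertion.

Write $W=\sum W_ie_i$ with $W_i$ analytic on the ambient ball. The functions $KW_i$ are at most $e^{CA^2L}$ on the complex ball. Their Taylor polynomials of degree $m=C'A^2L$ therefore approximate them to within $e^{-AL}$ on $B_{s/2}(y_0)$. For $|y-y_0|\geq s/4$ these polynomials are at most $e^{CA^2L}(4|y-y_0|/s)^m$, while $G\leq e^{-A^3L|y-y_0|^2/s^2}$. For large $A$ the product is at most $e^{-AL}$, and the same holds for derivatives. So $G$ times these polynomials defines $Y$.
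\end{proof}

To detect singularities, consider two further maps on a chart, with values in $\R^6$ in local coordinates:
\[
\ev_z=\partial_su_{\theta,x}(z),\qquad\ev_{z,z'}=u_{\theta,x}(z)-u_{\theta,x}(z').
\]
In the second, $z$ and $z'$ are an appreciable distance apart and their images are within $T^{-\sP}$ of each other.

\begin{prop}\label{onto}
At relevant points, the derivatives of $\kappa$, $(\kappa,\ev_z)$, and $(\kappa,\ev_{z,z'})$ are $\lambda$--onto with $\lambda$ appreciable.
\end{prop}

\begin{proof}
Let $(a,b)$ be a unit covector and $f=a\cdot\kappa+b\cdot\ev$. Suppose that all partial derivatives of $f$ are at most $e^{-L}$. We derive a contradiction for $L\geq\sK T$. Call a quantity \emph{small} if it is at most $e^{-L/\sK}$.

Let $\fd$ now be the linearization of \eqref{thick} at $u=u_{\theta,x}$. Since \eqref{iso} has mild inverse, there is a functional $\eta$ of mild norm on $C^{1/2}$ with
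\begin{equation}\label{dual}
a\cdot\dot\kappa+b\cdot\rd\,\ev(\xi)=\langle\eta,\fd\xi-\dot\kappa\rangle+\sum_i\partial_{w_i}f\cdot\xi(z_i)
\end{equation}
whenever $\xi$ vanishes at the marked points. Away from the sample points, $z$, and $z'$, the functional $\eta$ is a section solving the adjoint equation. By the similarity principle its poles are simple, except for a double pole at $z$ in the case of $\ev_z$. Twist by these poles to obtain a continuous section $\hat\eta$. It satisfies $|\delbar\hat\eta|\leq B|\hat\eta|$ in a bundle with curvature at most $B^2$, where $\int B^2\leq\sP$ and $\|B\|_{L^4}$ is mild.

Let $m$ be the supremum of $|\hat\eta|$ on a component. Let $D$ be one of its sheets through the inner half of its small window. By Lemmas~\ref{energy} and~\ref{capacity}, with $\ell=\sP T$, the ratio $|\eta|/m$ is appreciable somewhere near the middle of $D$. Let $q$ be the product of the squared distances to all other sheets there. By the two-constants theorem, $q|\eta|/m$ is appreciable at some $y_0\in D$.

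A variation $W$ of $Y$ supported in the small window changes $f$ by $-\langle\eta,\frac12\dot J\circ\rd u\circ j\rangle$. The pointwise map $W\mapsto\dot J\circ\rd u\circ j$ is onto the $(0,1)$--forms; in the symplectic case this is \cite[Lemma 3.2.2]{MS}. Apply Lemma~\ref{point} at $y_0$ to a section of the form $qW$, with accuracy $e^{-L/\sK}$. This section vanishes on the other sheets, and the derivative of $f$ along the resulting $Y$ is small by hypothesis. Hence $m$ is small.

For the map $\kappa$ itself, taking $\xi=0$ in \eqref{dual} now shows that $a$ is small, a contradiction. In the other two cases it suffices to show that $b$ is small, since then the first case applies. By \eqref{dual}, we need a moderate $\xi$ that vanishes at the marked points, solves $\fd\xi=0$ on discs of appreciable radius about $z$ and $z'$, and has $\rd\,\ev(\xi)=b$.

For $\ev_z$, cut off a local solution with the prescribed derivative, chosen to vanish at the nearby marked point if there is one. For $\ev_{z,z'}$, recall that the marked points have separated images. So one of $z$, $z'$ is an appreciable distance from all of them, and we cut off a local solution with the prescribed value there.
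\end{proof}

\begin{prop}\label{good}
Outside a set of probability at most $e^{-2T}$ the following hold.
\begin{enumerate}
\item No approximate curve at scale $T$ has negative index.
\item There is a mild number of embedded, possibly disconnected, $J_\theta$--holomorphic curves, called \textbf{good}, such that every approximate curve of index zero is negligibly close to one of them.
\item Good curves have area at most $\sP$, tubular neighbourhoods of appreciable radius, and normal Cauchy--Riemann operators with moderate inverse.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a cell and a chart, and set $R=\dim E$. Let $\rho$ be a small appreciable number. We show that each of the following events at a relevant point has conditional probability at most $e^{\sK T}\rho$, with $\sK$ independent of $\rho$. In each case we combine Proposition~\ref{onto}, Lemma~\ref{avoid}, and Fubini's theorem.

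\emph{The index is negative.} Then $|\kappa|\leq T^{\sP}\rho$ on the $\rho$--cube about $x$, which has volume at least $\rho^{R-1}$.

\emph{The index is zero and $\partial_x\kappa$ has a singular value at most $\rho$.} Then $|\kappa|\leq T^{\sP}\rho^2$ on a box about $x$ with one side $\rho$ and the others $\rho^2$. It has volume $\rho^{2R-1}$.

\emph{The index is zero and $|\ev_z|\leq\rho$ for some $z$.} Since $\rd u$ has mild $C^{1/2}$--norm, we may move $z$ to a grid of mesh $\rho^2$. The grid has $T^{\sP}\rho^{-4}$ points, and each contributes probability at most $e^{\sK T}\rho^6$.

Fix $\rho$ so that these events are sufficiently unlikely, and exclude them. Then $u$ is bi-Lipschitz on discs of some appreciable radius. Now take a new, smaller $\rho$.

\emph{The index is zero and $|\ev_{z,z'}|\leq\rho$ for two points not in such a disc.} Move both points to a grid of mesh $\rho$. The count is the same as before.

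The number of charts is mild, so the total probability can be made at most $e^{-2T}$. For the remaining $\theta$, every relevant point of index zero is negligibly close to a zero of $\kappa(\theta,\cdot)$. At that zero $\partial_x\kappa$ has moderate inverse, and $u$ is an embedding with moderate bi-Lipschitz constant. Define the good curves to be those given by zeros in $\frac12X$ with these bounds. Elliptic regularity gives the tubular neighbourhood. The linearization of $\delbar_{J,j_\mu}u$ in $(u,\mu)$ has a moderate right inverse. So does its quotient, the normal operator, which has index zero.

Finally, the Taylor polynomial of $\kappa(\theta,\cdot)$ of degree $\sK T$ approximates it on $\frac34X$, in $C^2$, to any prescribed appreciable accuracy. The zeros above therefore give distinct non-degenerate zeros of this polynomial map. By B\'ezout's theorem there are at most $(\sK T)^{\sP}$ of them, and this number is mild.
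\end{proof}

\section{Quantitative super-rigidity}\label{super}

In this section $\fd$ denotes a normal Cauchy--Riemann operator. As in \cite{Tau,Eft,Wen}, we decompose its pull-back into twisted operators. The obstacle to transversality is that Petri's condition may fail. Wendl \cite[Section 5]{Wen} overcomes this by varying the Petri map itself, at the level of formal jets. We use the same second variation, but apply it to global solutions and estimate it by a residue.

\begin{prop}\label{gap}
Let $s_0$ be appreciable. Outside a set of probability at most $e^{-2T}$ the following holds. Let $\Sigma$ be a component of a good curve, with normal bundle $N$. Let $\pi$ be a possibly disconnected branched cover of $\Sigma$ of degree at most $\sP$, with at most $\sP$ branch values, at least $e^{-2T}$ apart. If $\xi$ is a section of $\pi^*N$ and $\fd\xi$ vanishes within distance $s_0$ of the branch values, then
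\[
\sup|\xi|\leq e^{\sK T}\|\fd\xi\|_{L^4}.
\]
\end{prop}

We first reduce to finite dimensions. Decompose the local system $\pi_*\R$ orthogonally into irreducible real summands. It suffices to treat one summand $V$. Let $p_1,\dots,p_b$ be the branch values around which $V$ has non-trivial monodromy. Let $\hat\Sigma$ be the connected Galois cover that trivializes $V$, and let $G$ be its group. Then $|G|\leq\sK$, and there are at most $\sK$ possible monodromies. Sections of $N\otimes V$ are understood as equivariant sections on $\hat\Sigma$. By the twisted index formula \cite[Theorem 4.1]{Wen}, the twisted operator $\fd_V\colon W^{1,4}\to L^4$ has index
\[
-2\sum_{i=1}^b\dim(V/V_i)\leq-2b,
\]
where $V_i$ is the subspace fixed by the monodromy around $p_i$.

Lemmas~\ref{energy} and~\ref{capacity} apply on $\hat\Sigma$ with $A=\sK$ and $\ell=\sK T$. Indeed, $\int B^2\leq\sK$ by Theorem~\ref{Zhang}. For the metric, use $\tilde g$ from Section~\ref{approx}, with the $p_i$ added to $Z$. For $\Omega$, take the complement of discs of small appreciable radius about $Z$; this loses nothing, by H\"older continuity.

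As in Lemma~\ref{sample}(2), evaluation at $\sK$ sample points therefore gives a surjection $e$ onto some $\R^k$ with
\[
\|\xi\|_{W^{1,4}}\leq e^{\sK T}(\|\fd_V\xi\|_{L^4}+|e(\xi)|).
\]
As in Proposition~\ref{chart}, choose a complement $E$ to $\fd_V(\ker e)$ with moderate bounds. Choose it to vanish on a sheet $D$ of radius $1/\sK$ that is far from $Z$ and from the sample points. For $v\in\R^k$ there is a unique $\xi$ with $e(\xi)=v$ and $\fd_V\xi\in E$. Set $\Phi v=\fd_V\xi$. Then
\begin{equation}\label{excess}
\Phi\colon\R^k\to E,\qquad\dim E\geq k+2b,
\end{equation}
and it suffices to show that $|\Phi v|$ is appreciable for all unit vectors $v$.

Subdivide the cells into cells with small appreciable sides. By Proposition~\ref{good}(3), a good curve continues over such a cell as a family of normal graphs. Over each cell, the data $(\Sigma,p,V)$ fall into a moderate number of families, in each of which $p=(p_i)$ ranges over a small cube. Within a family, identify the curves, the branch values, and the normal bundles smoothly. These identifications lift to bi-Lipschitz maps of the covers. Hence we may use the same $e$ and $E$ throughout the family, and $\Phi$ has moderate derivatives in $(Y,p)$ up to order three.

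\begin{lemma}\label{hessian}
Let $R\leq\sK$, and let $v\in\R^k$ and $w\in E^*$ be unit vectors. Wherever $|\Phi v|\leq e^{-\sK T}$, the Hessian of $f=\langle w,\Phi v\rangle$ with respect to $\theta$ has an appreciable $R\times R$ minor.
\end{lemma}

\begin{proof}
\emph{Step 1: the Petri kernel is appreciable.} Let $\xi$ correspond to $v$. Let $\eta$ be the element of $L^{4/3}$ that annihilates $\fd_V(\ker e)$ and restricts to $w$ on $E$. It solves the adjoint equation, with simple poles at the sample points. Trivialize $V$ and $N=\R^4$ over $D$, and set
\[
P(z,z')=\sum_{j=1}^{\dim V}\xi_j(z)\,\eta_j(z')^{\mathsf T}.
\]
Because $V$ is irreducible, the mean of $\langle gx,y\rangle^2$ over $g\in G$ is $|x|^2|y|^2/\dim V$. So for every unit vector $y\in V$, the section $\langle\xi,y\rangle$ on $\hat\Sigma$ has appreciable supremum. It almost solves the equation, since $\Phi v$ is tiny. By Lemmas~\ref{energy} and~\ref{capacity}, it is appreciable somewhere in each disc of radius $1/\sK$ in $D$. The same holds for $\eta$.

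Choose $R$ disjoint discs of radius $1/\sK$ along a segment in $D$. Near the centre of each, choose a point $z_l$ where $\eta$ is appreciable. Then $P(\cdot,z_l)$ is appreciable somewhere in each disc of radius $1/\sK$ about $z_l$.

\emph{Step 2: the second variation.} If $W$ vanishes on $\Sigma$, then replacing $Y$ by $Y+W$ fixes $\Sigma$. It adds to $\fd$ a term $a$ of order zero that is linear in the normal derivative of $W$. As in Proposition~\ref{onto}, the value of $a$ at a point is arbitrary. For $a$ supported in $D$,
\[
\partial_af=\int_D\operatorname{tr}\bigl(a(z)P(z,z)\bigr).
\]
The second variation thus has a kernel that is analytic, with moderate bounds, at distance $1/\sK$ from the diagonal. Its value at $(z,z_l)$ on a matrix $\alpha$ is the variation of $P(z,z)$ under the point mass $\alpha\delta_{z_l}$. Near $z_l$ this variation is
\begin{equation}\label{H}
H_{l,\alpha}(z)=-\mathcal G(z)\,\alpha\,P(z_l,z)-P(z,z_l)\,\alpha\,\mathcal G^*(z)+(\text{analytic}),
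\end{equation}
where $\mathcal G$ and $\mathcal G^*$ are local fundamental solutions of $\fd$ and its transpose with pole at $z_l$.

\emph{Step 3: the residue.} Take $z_l=0$, rescale the disc to unit size, and treat $z$ and $\bar z$ as independent complex variables. On $N\otimes\C$,
\[
\fd=\pi'\partial_{\bar z}+\pi''\partial_z+\mathcal A(z,\bar z),
\]
where $\pi'$ and $\pi''$ are the projections onto the $(1,0)$ and $(0,1)$ parts. By Picard iteration, solutions $\sigma$ of $\fd\sigma=0$ correspond boundedly to their Goursat data $\pi'\sigma(z,0)$ and $\pi''\sigma(0,\bar z)$. The fundamental solution has the classical form \cite{Vek}
\[
\pi\,\mathcal G=\frac{U'(\bar z)}{z}+\frac{U''(z)}{\bar z}+U\log(z\bar z)+(\text{holomorphic}).
\]
Here $U'$ solves $\partial_{\bar z}U'+\pi'\mathcal A(0,\bar z)U'=0$ with $U'(0)=\pi'$, and $U''$ is defined symmetrically. The solution $U$ has the Goursat data that cancel the remaining poles of $\fd\mathcal G$. In particular, $\pi''U'=0$. The same form holds for $\mathcal G^*$. Its coefficient $U^{*\prime}(\bar z)$ of $1/z$ is invertible on the $(1,0)$ part.

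Therefore $H_{l,\alpha}=F_1/(z\bar z)+F_2\log(z\bar z)$, with $F_1$ and $F_2$ holomorphic and moderate. By \eqref{H},
\[
\pi''F_1(0,\bar z)=-\frac{\bar z}{\pi}\,\pi''P\bigl((0,\bar z),0\bigr)\,\alpha\,U^{*\prime}(\bar z),
\]
and symmetrically for $\pi'F_1(z,0)$. The real matrices span all complex ones. So, as $\alpha$ runs through a basis, these residues control the Goursat data of $P(\cdot,z_l)$. By Step 1, $F_1$ is appreciable for some $\alpha=\alpha_l$. Set $H_l=H_{l,\alpha_l}$.

\emph{Step 4: independence.} Let $H=\sum c_lH_l$ with $\max|c_l|=|c_{l_0}|=1$. Near $z_{l_0}$ it has the form above, and the other summands do not contribute to the residues. Suppose that $|H|\leq e^{-L}$ on a real annulus around $z_{l_0}$. Continuation along the loop $(e^{i\phi}z,\bar z)$ changes $H$ by $2\pi iF_2$. By the two-constants theorem, first $F_2$ and then $F_1$ is at most $e^{\sK T-L/C}$. Hence $H$ is appreciable somewhere on the annulus.

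Fix a disc $D'\subset D$ away from the segment. It is reached from the annulus by a chain of at most $\sP$ discs that avoid all $z_l$. So $H$ is appreciable somewhere on $D'$. Choosing one at a time, we find points $z'_m\in D'$ and matrices $\alpha'_m$ such that the $R\times R$ matrix $\operatorname{tr}(\alpha'_mH_l(z'_m))$ has appreciable determinant.

Now apply Lemma~\ref{point} at the points $z_l$ and $z'_m$. Use sections $W$ that vanish on $D$ with the required normal derivatives, multiplied by the squared distances to the other sheets of $\Sigma$. This reproduces the matrix, to any appreciable accuracy, as the Hessian of $f$ evaluated on sums $\sum c_\iota Y_\iota$ with moderate $\sum|c_\iota|$. Expanding the determinant multilinearly gives the required minor.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gap}]
Fix a cell and a family. Let $R$ be one more than the dimension of the space of triples $(p,v,w)$. Suppose that, for some triple, $\Phi v$ and all $\partial_{\theta_\iota}f$ are at most $\rho_1$. By Lemma~\ref{hessian}, some $R$ of these derivatives form a map whose derivative is $\lambda$--onto, with $\lambda$ appreciable and independent of $\rho_1$. There is a moderate number of choices for them. By Lemma~\ref{avoid} and Fubini's theorem, this event has probability at most $e^{\sK T}\rho_1$. Fix a sufficiently small appreciable $\rho_1$ and exclude it.

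Wherever $|\Phi v|\leq\rho\leq\rho_1$, the derivative of $\Phi v$ is now $\rho_1$--onto. The parameters $(p,v)$ have dimension $2b+k-1$, which is less than $\dim E$ by \eqref{excess}. So Lemma~\ref{avoid} bounds the probability that such $(p,v)$ exist by $e^{\sK T}\rho$. Sum over the families and choose $\rho$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $T_0\geq\sP$. Exclude the exceptional sets of Propositions~\ref{good} and~\ref{gap} at all scales $S^{4i}T_0$ with $i\leq\sP$. Their total probability is at most $e^{-T_0}$.

Let $u$ consist of one or two simple $J_\theta$--holomorphic curves, each of non-positive index and area at most $\Lambda$. Let $T$, $v$, and $Z_0$ be given by Proposition~\ref{coarse}. Each component of $v$ is itself an approximate curve, so it has non-negative index. By Proposition~\ref{coarse}(1), all components of $u$ and $v$ have index zero. Therefore $v$ is negligibly close to a good curve. Each component of $u$ lies within negligible distance of one component of that curve.

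\begin{prop}\label{equal}
Each component of $u$ parametrizes a component of the good curve.
\end{prop}

This is an effective version of the rescaling argument in \cite{DW}.

\begin{proof}
We may assume that $u$ is connected. Let $\Sigma$ be the nearby component, and let $y$ be the normal displacement of $u$ from $\Sigma$. Suppose that the negligible number $\eps=\max|y|$ is positive. For each point of $Z_0$ within $e^{-2T}$ of $\Sigma$, choose a nearest point $p_i\in\Sigma$.

We first show that $y$ does not concentrate near the $p_i$. Take coordinates $(z,y)$ in which $\Sigma=\{y=0\}$. Because $\Sigma$ is $J$--holomorphic,
\[
\rd|y|^2\circ J=O(|y|)\,\rd y+O(|y|^2)\,\rd z.
\]
Hence the Levi form of $|y|^2$ is positive in normal directions, $O(|y|)$ in mixed directions, and $O(|y|^2)$ in tangential ones, with moderate constants. It is therefore at least $-e^{\sK T}|y|^2$, and $|y|^2+e^{\sK T}\eps^2d_{p_i}^2$ is subharmonic on $u$ near $p_i$. By the maximum principle there is an appreciable $s_0$ such that $|y|\geq\eps/2$ somewhere outside the discs of radius $4s_0$ about the $p_i$. This is the $s_0$ used in Proposition~\ref{gap}; we take it so small that these discs are disjoint.

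Set $s=\max\{\eps,e^{-ST}\}^{1/4}$, which is negligible. By Proposition~\ref{coarse}(2), the sheets of $u$ outside the discs of radius $s$ about the $p_i$ are graphs over $\Sigma$. They form a covering space of degree at most $\sP$, which extends to a branched cover $\pi$ of $\Sigma$. Elliptic estimates and the equation for a graph give
\[
|\nabla y|\leq e^{\sK T}\eps/s,\qquad|\fd y|\leq e^{\sK T}(|y|^2+|y||\nabla y|).
\]
Thus $|\fd y|/\eps$ is negligible.

Cut $y$ off between the radii $s$ and $2s$. In a coordinate $\zeta$ with $\pi(\zeta)=\zeta^m$, the resulting error has $L^{4/3}$--norm at most $e^{\sK T}\eps s^{1/(2m)}$. This is again $\eps$ times a negligible number. Remove the error by solving the linear equation in $W^{1,4/3}$ over the discs of radius $4s_0$, and cut off the correction between the radii $s_0$ and $2s_0$. There the correction is small in $W^{1,4}$, by interior regularity.

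The outcome is a section $\xi$ of $\pi^*N$ with $\sup|\xi|\geq\eps/2$. It solves $\fd\xi=0$ within distance $s_0$ of the $p_i$, and $\|\fd\xi\|_{L^4}/\eps$ is negligible. This contradicts Proposition~\ref{gap}. Hence $\eps=0$. Since $u$ is simple, it parametrizes $\Sigma$.
\end{proof}

Every curve counted by $N(J_\theta,\Lambda)$ is thus a component of a good curve at one of the scales. With $S=\sK$, Proposition~\ref{good}(2) gives
\[
N(J_\theta,\Lambda)\leq\sum_{i\leq\sP}(S^{4i}T_0)^{\sP}\leq T_0^{\sP}.
\]
Taking $T_0$ to be $\sP$ times the parameter $T$ of Theorem~\ref{main} proves the bound.

By the Borel--Cantelli lemma, almost every $\theta$ avoids the exceptional sets for all large integers $\Lambda$, with $T_0=\sP\geq\Lambda$. For such $\theta$, the argument above shows that no simple curve has negative index, and that those of index zero are embedded and pairwise disjoint. Any given branched cover of one of them satisfies the hypotheses of Proposition~\ref{gap} once $\Lambda$ is large. Hence $J_\theta$ is super-rigid. \qed

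\end{document}
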